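\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\LL}{\mathsf L}
\newcommand{\ee}{\mathfrak e}
\newcommand{\ep}{\varepsilon}
\newcommand{\pv}{\mathrm{p.v.}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[The Peskin problem with rough tension and quasiconformal data]{Critical well-posedness for the 2D Peskin problem with rough tension and quasiconformal data}
\author{Claude}
\date{Autonomous unpublished manuscript}

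\begin{document}
\begin{abstract}
We prove global well-posedness and exponential convergence to a circle for the two-dimensional Peskin problem when the initial string is the image of the unit circle under any quasiconformal map with dilatation close to one. The string need not be Lipschitz, well stretched, or rectifiable. The tension law is only assumed to be increasing and bi-Lipschitz in logarithmic coordinates. For small Lipschitz perturbations, this is needed only near the equilibrium stretch. Two analytic examples show that, in general, neither of the two bounds on the law can be dropped.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The \textit{Peskin problem} describes a closed elastic string carried by the Stokes flow that its own tension generates. It comes from the immersed boundary method \cite{Peskin}, and uniformly parametrized circles are steady states. When the tension depends nonlinearly on the stretch, the equation is quasilinear. In that case Garc\'ia-Ju\'arez and Haziot \cite{GJH} proved that circles are asymptotically stable under perturbations which are small in $\dot W^{1,\infty}\cap\dot B^{3/2}_{2,\infty}$, a critical space containing corners.

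In this paper we remove both of these norms, together with the smoothness of the tension law. We ask only that the initial string send each triangle inscribed in the unit circle to a nearly similar triangle. This allows corners, spirals, snowflakes, and points of zero or infinite stretch. The law may have kinks, so the equation need not have a linearization at the circle.

\subsection{Presentation of the problem}
Let $\T=\mathbb R/2\pi\mathbb Z$, and let $X(\cdot,t):\T\to\C$ be the position of the string. The tension is $\cT(|X'|)$, where $\cT:(0,\infty)\to(0,\infty)$, and we set $T(r)=\cT(r)/r$. For two fluids of unit viscosity, the problem is (see \cite{CS,GJH})
\begin{equation}\label{eq}
\partial_tX=\cN(X),\qquad \cN(X)(s)=\frac1{4\pi}\pv\int_\T\re\Big[\frac{X'(r)^2}{(X(r)-X(s))^2}\Big](X(r)-X(s))\,T(|X'(r)|)\,dr,
\end{equation}
with $X(\cdot,0)=X_0$. We compare $X$ with the unit circle through
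\[
D_X(s,r)=\frac{X(r)-X(s)}{e^{ir}-e^{is}},\qquad d_X(s)=D_X(s,s)=\frac{X'(s)}{ie^{is}} .
\]
The string is \textit{well stretched} if $\inf|D_X|>0$. An \textit{embedding} is a continuous injective map $\T\to\C$.

Given $\alpha\in(0,1)$, a \textit{solution} on $[0,\bar t]$ is a function $X\in C(\T\times[0,\bar t])\cap C((0,\bar t];C^{1,\alpha})$ which, for $t>0$, is well stretched and satisfies \eqref{eq} pointwise. It is \textit{regular} if moreover $X_0$ is well stretched and $X\in C([0,\bar t];C^{1,\alpha})$.

\subsection{Statement of the main results}
We write $|r-s|$ for the distance in $\T$, and define the \textit{distortion} of an embedding by
\begin{equation}\label{dist}
[X]=\sup_{0<|r-s|\le|r'-s|}\bigg|\frac{X(r)-X(s)}{X(r')-X(s)}-\frac{e^{ir}-e^{is}}{e^{ir'}-e^{is}}\bigg| .
\end{equation}
It vanishes exactly on the circles $a_0+a_1e^{is}$. Our hypothesis on the law is
\begin{equation}\label{law}
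(a/b)^{\gamma_0}\le \cT(a)/\cT(b)\le (a/b)^{\gamma_1}\qquad\text{for all }a\ge b>0 .
\end{equation}

\begin{theorem}\label{main}
Let $0<\gamma_0\le\gamma_1<\infty$. There are $\alpha\in(0,\frac16]$ and $C,\ep_0,\ep_1>0$, with $C\ep_0<\ep_1$, such that the following holds. Let $\cT$ satisfy \eqref{law}, and let $X_0$ be an embedding with $[X_0]\le\ep\le\ep_0$. Set $r_0=|D_{X_0}(0,\pi)|$ and $\theta=T(r_0)t$.
\begin{enumerate}
\item[(i)] There is a global solution of \eqref{eq} with datum $X_0$ and $\sup_t[X(t)]\le C\ep$. On any time interval, it is the only solution with this datum such that $\liminf_{t\to0^+}[X(t)]<\ep_1$.
\item[(ii)] We have $X''\in L^2_{\rm loc}(\T\times(0,\infty))$ and $\|X(t)-X_0\|_{L^\infty}\le C\ep r_0\min\{1,\theta\}^{1/2}$. For each $s$ and each $t>0$ there is $r\ne s$ with $|d_X(s,t)/D_{X_0}(s,r)-1|\le C\ep$.
\item[(iii)] There are $\widetilde a_0\in\C$ and $\widetilde a_1\ne0$ such that
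\[
\|X(t)-\widetilde a_0-\widetilde a_1e^{is}\|_{C^{1,2\alpha}}\le C\ep r_0(1+\theta^{-1/2})e^{-\lambda t},\qquad \lambda=\tfrac14\min\{\gamma_0,2\}\,T(|\widetilde a_1|).
\]
\item[(iv)] Within this class of data and laws, if $X_0^n\to X_0$ uniformly and $\cT_n\to\cT$ pointwise, then the solutions converge uniformly on bounded time intervals.
\end{enumerate}
\end{theorem}

\begin{remark}\label{examples}
For small $\ep$, each of the following conditions implies $[X_0]\le C\ep$ (see Section~\ref{prelim}):
\begin{enumerate}
\item[(a)] $X_0(s)=f(e^{is})$, where $f:\C\to\C$ is $(1+\ep)$-quasiconformal;
\item[(b)] $X_0\in W^{1,1}$ and $d_{X_0}=e^\psi$, where $\psi$ is complex valued and $\|\psi\|_{BMO}\le\ep$;
\item[(c)] $\|X_0-e^{is}\|_{\dot B^1_{\infty,\infty}}\le\ep\inf|D_{X_0}|$.
\end{enumerate}
In (a), the maps $f(z)=(z-1)|z-1|^a$ with small $a\in\C$ give spirals and points of zero or infinite stretch. Class (a) also contains curves of Hausdorff dimension greater than one \cite{BP}.
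\end{remark}

\begin{remark}
For $\cT(r)=r^{\gamma_0}$, the rate $\lambda$ equals the spectral gap of the linearized system in \cite[Section 2.2]{GJH}.
\end{remark}

For bi-Lipschitz data, no condition is needed at zero or infinite stretch.

\begin{corollary}\label{cor}
Let $\cT$ be positive, increasing and bi-Lipschitz on $J=[\frac1{2L},2L]$, where $L>1$. Suppose that $L^{-1}\le|D_{X_0}|\le L$ and $\|X_0-e^{is}\|_{\dot B^1_{\infty,\infty}}\le\ep$, with $\ep$ small depending on $\cT$ and $L$. Then {\rm(i)--(iii)} hold, with constants depending on $\cT$ and $L$, with $\gamma_0,\gamma_1$ the exponents in \eqref{law} for $a,b\in J$, and with uniqueness among solutions which also satisfy $|X'|\in J$. If $\|X_0'-ie^{is}\|_{L^\infty}\le\ep$, then $\sup_t\|X'(t)-ie^{is}\|_{L^\infty}\le C\ep$.
\end{corollary}

This covers all the laws and data of \cite[Theorem 1.1]{GJH}. We do not track the $\dot B^{3/2}_{2,\infty}$ norm estimated there, which may be infinite for our data.

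One would like Theorem~\ref{main} to hold for every smooth law with $\cT,\cT'>0$. This is false. The first law below satisfies the lower bound in \eqref{law}, and the second satisfies the upper bound.

\begin{theorem}\label{neg}
Let $\cT(r)=re^{-1/r}$ or $\cT(r)=1-e^{-r}$. For every $\ep>0$ there are $t_0>0$ and smooth well-stretched data $X_0^n$, with $[X_0^n]\le\ep$, which converge uniformly to an embedding and have the following property. If the regular solutions $X^n$ exist on $[0,t_0]$, satisfy $(X^n)''\in L^2_{\rm loc}$ for $t>0$, and converge pointwise to $X$, then for every $t\le t_0$
\[
\lim_{s\to0}\frac{|X(s,t)-X(0,t)|}{|s|}=\begin{cases}0&\text{for the first law,}\\ \infty&\text{for the second law.}\end{cases}
\]
In particular, the conclusion of Theorem~\ref{main} fails for both laws, whatever the constants.
\end{theorem}

We do not settle whether, for Lipschitz data, the bi-Lipschitz assumption on $\cT$ in Corollary~\ref{cor} can be relaxed to strict monotonicity.

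\subsection{Historical considerations}
For the linear law $\cT(r)=r$, Lin and Tong \cite{LT} and Mori, Rodenberg and Spirn \cite{MRS} proved local well-posedness and stability of circles in subcritical spaces. Critical results followed in the Wiener algebra \cite{GMS} and, in the work of Chen and Nguyen \cite{CN}, for well-stretched data in $\dot B^1_{\infty,\infty}$. Tong \cite{Tong} constructed global solutions for straight strings in the energy class. Tong and Wei \cite{TW} obtained global solutions for subcritical data under a condition on the shape alone, and extended their extremum principles to general laws. Their theorem allows large variations of the stretch and is not contained in ours.

For nonlinear laws, local well-posedness is due to Rodenberg \cite{Rod} in little H\"older spaces, and to Cameron and Strain \cite{CS} in $\dot B^{3/2}_{2,1}$ with $\cT\in C^{1,1}_{\rm loc}$. After the global theorem of \cite{GJH}, Chen, Hu and Nguyen \cite{CHN1,CHN2} developed a critical Schauder theory. It applies to smooth laws and well-stretched Lipschitz data, with the distance to smooth curves measured in Lipschitz or Besov norms. In three dimensions, asymptotic stability in $W^{1,\infty}$ was recently proved in \cite{3D}. To our knowledge, the available well-posedness results for nonlinear laws all require a bounded tangent vector and a continuously differentiable law. In \cite{GJH}, degeneration of the dissipation is named as the obstacle to unbounded tangent vectors. Theorem~\ref{main} overcomes it under \eqref{law}, and Theorem~\ref{neg} shows that it is real for other laws.

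Our proof borrows several ideas. Conditions like \eqref{dist} go back to Tukia and V\"ais\"al\"a \cite{TV}. Handling measurable coefficients in $L^p$, with $p$ slightly above $2$, is the method of Bojarski \cite{Boj} and Meyers \cite{Mey}. Scale-invariant local space-time norms are used for rough data in \cite{KL}, and coefficients are frozen separately at each point in \cite{CHN1}. The removal of the Fourier modes $0,1$ and the pairing of the modes $n,2-n$ come from \cite{GJH}. The reduction of circular strings to the scalar equation of \cite{Tong} was found, for the linear law, in \cite{TW}.

\subsection{Outline}
Section~\ref{linear} contains the geometry of small distortion and a weighted estimate for the Poisson semigroup. In Section~\ref{nonlin} we normalize the problem at an arbitrary chord of $X_0$. The coefficients then degenerate only like a small power of the distance to that chord, and we obtain an estimate for the difference of two solutions. Section~\ref{short} applies this estimate three times. Comparison with a circle gives smallness, comparison with a translate gives regularity, and comparison with a second solution gives uniqueness. Section~\ref{global} treats large times and completes the proof of Theorem~\ref{main}. Theorem~\ref{neg} is proved in Section~\ref{counter}.

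\section{Study of the linear problem}\label{linear}
\subsection{Preliminaries}\label{prelim}
Until Section~\ref{counter}, constants depend only on $\gamma_0,\gamma_1$, and $\ep,\delta>0$ are small in terms of these. We write $h=|r-s|$ and $a\cdot b=\re(\bar ab)$. The Hilbert transform $H$ has symbol $-i\operatorname{sgn}n$, and $\Lambda=H\partial_s$. The function $\LL(a,b)=|\operatorname{Log}(a/b)|$, with the principal branch, is a distance on $\C\setminus\{0\}$. We set
\[
F(z)=T(|z|)z,\qquad F_X=F(X')=ie^{is}F(d_X),
\]
and a subscript $\circ$ refers to the steady state $e^{is}$.

Equation \eqref{eq}, condition \eqref{law} and the distortion are invariant under
\begin{equation}\label{scale}
X(s,t)\mapsto b^{-1}e^{-is_0}X\big(s+s_0,\,t/T(|b|)\big),\qquad \cT(r)\mapsto\cT(|b|r)/\cT(|b|),
\end{equation}
where $b\in\C\setminus\{0\}$. This divides $D_X$ by $b$ and makes $\cT(1)=1$, which we assume from now on. Then $|\log T(r)|\lesssim|\log r|$. For almost every $z$ the matrix $DF(z)$ is symmetric, with eigenvalues $T(|z|)$ and $\cT'(|z|)\in[\gamma_0,\gamma_1]\,T(|z|)$. We may therefore fix $\nu>0$ and $k\in(0,1)$ such that
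\begin{equation}\label{ell}
|\nu(z-z')-\tfrac14(F(z)-F(z'))|\le k\nu|z-z'|
\end{equation}
whenever $z,z'$ lie in a common disc of radius $\frac12$ centered on the unit circle.

The Stokeslet acts on $c\in\C$ by $G(z)c=\frac1{4\pi}(-c\log|z|+\frac12c+\frac12\bar c\,z/\bar z)$. Differentiation shows that $\cN(X)=\mathcal K_XF_X$, where $\mathcal K_X\phi=-\pv\int\partial_r[G(X(r)-X(s))]\phi(r)\,dr$. Inserting $X(r)-X(s)=(e^{ir}-e^{is})D_X$ gives
\begin{equation}\label{dec}
\mathcal K_X\phi=-\frac14H\phi+\int_\T\partial_rB_X(s,r)\phi(r)\,dr,\qquad
B_Xc=\frac1{4\pi}\Big(c\log|D_X|+\frac{e^{i(r+s)}}2\frac{D_X}{\overline{D_X}}\,\bar c\Big).
\end{equation}
Both terms annihilate constants. Also $\mathcal K_X(iX)=0$, because $G$ is divergence free and $iX'$ is normal to the curve. We will use the identities
\begin{equation}\label{dD}
\partial_rD=\frac{ie^{ir}(d(r)-D)}{e^{ir}-e^{is}},\qquad
\partial_sD=\frac{ie^{is}(D-d(s))}{e^{ir}-e^{is}},\qquad
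\partial_s\partial_rD=\frac{ie^{is}\partial_rD-ie^{ir}\partial_sD}{e^{ir}-e^{is}} .
\end{equation}

\begin{lemma}\label{chord}
{\rm(a)} If $[X]\le\ep$, and $h=|r-s|$ and $h'=|r'-s'|$ are positive, then
\begin{equation}\label{chain}
\LL(D_X(s,r),D_X(s',r'))\lesssim\ep\log\frac{(h+h'+|s-s'|)^2}{hh'} .
\end{equation}
{\rm(b)} Conversely, if an embedding satisfies \eqref{chain} for $s=s'$, then $[X]\lesssim\ep$.

\noindent{\rm(c)} Let $[X]\le\ep$. Suppose that for each $s$ there is $\rho\in(0,\pi]$ such that, for all $r$,
\[
\LL\big(D_Y(s,r),D_X(s,s+\max\{h,\rho\})\big)\lesssim\ep .
\]
Then $[Y]\lesssim\ep$.
\end{lemma}
\begin{proof}
For $s=s'$ and $h\le h'$, the expression in \eqref{dist} is comparable to $\frac h{h'}|D_X(s,r)/D_X(s,r')-1|$. This gives (b), since $x^{-1}((4x)^{C\ep}-1)\lesssim\ep$ for $x\ge1$. It also gives (a) when $s=s'$ and $h'\le2h$, and then whenever $s=s'$ by a dyadic chain. In general let $\ell=\max\{h,h',|s-s'|\}$. One of the points $u=s\pm\ell/2$ satisfies $\ell/2\le|u-s'|\le3\ell/2$. Since $D_X$ is symmetric, we may pass through the chords $(s,r),(s,u),(s',u),(s',r')$. Part (c) follows from (a) and (b).
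\end{proof}

\begin{proof}[Proof of Remark~\ref{examples}]
(a) After composing with similarities, the expression in \eqref{dist} is $|f(z)-z|$, where $f$ fixes $0,1$ and $|z|\le1$. Such normalized maps depend holomorphically on their Beltrami coefficient, and are uniformly bounded on the unit disc when it has norm at most $\frac12$ \cite{AB}. The Schwarz lemma gives the claim.

(b) By the John--Nirenberg inequality, $D_{X_0}(s,r)=e^{\psi_J}(1+O(\ep))$, where $\psi_J$ is the mean over the short arc $J$ from $s$ to $r$. The usual logarithmic bound for differences of means gives \eqref{chain} for $s=s'$.

(c) For $Y$ in the Zygmund class and $h\le h'$, we have $|D_Y(s,r)-D_Y(s,r')|\lesssim\|Y\|_{\dot B^1_{\infty,\infty}}\log(2h'/h)$. Apply this to $Y=X_0-e^{is}$.
\end{proof}

\subsection{The linear problem in weighted spaces}
Let $0<t_1\le R\le\pi$, $I=[-R,R]$ and $\eta=\frac1{100}$. For $p\in(2,3]$ and $M\ge1$ set
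\[
\omega(s)=\Big(1+\frac{|s|}{MR}\Big)^{-3/4},\qquad \|V\|_*=R^{-2/p}\|\omega V\|_{L^p(\T\times(0,t_1))},\qquad m(s,t)=\frac{2R+|s|}t\ge2 .
\]
The next lemma fixes $p$, $M$ and the exponent $\alpha=\frac12-\frac1p$. Direct integration then gives
\begin{equation}\label{mnorm}
\|m^{6\eta}\|_*\lesssim1 .
\end{equation}

\begin{lemma}\label{lin}
One can choose $p$ and $M$ so that the solution of $\partial_tW+\nu\Lambda W=\Lambda\Psi+\partial_sg+f$, $W(0)=0$, satisfies
\begin{equation}\label{lin1}
\nu\|W\|_*\le k^{-1/2}\|\Psi\|_*+C\|g\|_*+CR\|f\|_* .
\end{equation}
Moreover, if $s,s'\in I$, $t\le t_1$ and $W(t)$ is continuous, then
\begin{equation}\label{lin2}
\Big|\int_{s'}^sW(x,t)\,dx\Big|\lesssim R^{1-2\alpha}|s-s'|^{2\alpha}\big(\|\Psi\|_*+\|g\|_*+R\|f\|_*\big),
\end{equation}
where $|s-s'|$ is measured in $I$.
\end{lemma}
\begin{proof}
The kernels $P_t(y)$ and $Q_t(y)$ of $e^{-\nu t\Lambda}$ and $He^{-\nu t\Lambda}$ are the real and imaginary parts of $\frac1{2\pi}\frac{1+z}{1-z}$, with $z=e^{-\nu t+iy}$. For $t\le\pi$ we have $|1-z|\approx t+|y|$, so
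\begin{equation}\label{poi}
P_t\lesssim\frac t{(t+|y|)^2},\qquad |P_t'|\lesssim\frac t{(t+|y|)^3},\qquad |Q_t'|\lesssim\frac1{(t+|y|)^2} .
\end{equation}
Duhamel's formula reads $W=Q'*\Psi+P'*g+P*f$, with convolution in space and time.

The operator $\nu Q'*$ has symbol $\nu|n|/(i\xi+\nu|n|)$. Its norm on $L^2$ is at most $1$, and it is bounded on $L^3$ by the Marcinkiewicz multiplier theorem. By interpolation, its norm on $L^p$ is at most $k^{-1/4}$ for some $p\in(2,3]$, which we fix. The operator $P'*=-HQ'*$ is then bounded on $L^p$ too.

Since $|\omega(s)/\omega(r)-1|\le(h/MR)^{3/4}$, Young's inequality shows that conjugating by $\omega$ changes the norms of these two operators by at most
\[
C\int_0^R\!\int_{\mathbb R}\frac{(|y|/MR)^{3/4}}{(t+|y|)^2}\,dy\,dt\lesssim M^{-3/4}.
\]
In the same way $\|P*f\|_*\lesssim R\|f\|_*$. Taking $M$ large gives \eqref{lin1}.

For \eqref{lin2} we may assume that $\ell=|s-s'|\le R$. By the formula for $P+iQ$ and by \eqref{poi}, the integrals over $x\in[s',s]$ of $Q'_\sigma(x-r)$, $P'_\sigma(x-r)$ and $R^{-1}P_\sigma(x-r)$ are all bounded by a multiple of
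\[
K(r,\sigma)=\frac\ell{(\sigma+|r-s|)(\sigma+|r-s'|)},\qquad 0<\sigma\le R .
\]
We estimate $K/\omega$ in $L^{p'}$, where $1<p'<2$. By scaling, the region $|r-s|\le4R$ contributes $O(\ell^{1-2/p})$. Elsewhere $K/\omega\lesssim\ell R^{-3/4}|r-s|^{-5/4}$, which contributes $O(\ell R^{-2/p})=O(\ell^{1-2/p})$. H\"older's inequality gives \eqref{lin2}.
\end{proof}

\section{Analysis of the nonlinearity}\label{nonlin}
In this section and the next, $[X_0]\le\ep$ and $0<\bar t\le1$. We assume that the problem is \textit{normalized}, meaning that $D_{X_0}(0,\pi)=1$ and $\cT(1)=1$.

\subsection{Frames}
A \textit{frame} is a pair $(s_0,R)\in\T\times(0,\pi]$. Its slope and its time scale are
\[
b(s_0,R)=D_{X_0}(s_0,s_0+R),\qquad \tau(s_0,R)=R/T(|b(s_0,R)|).
\]
By Lemma~\ref{chord}, $R^{1/2}\lesssim T(|b|)\lesssim R^{-1}$ and $\tau(s,\pi)>1$. Hence, for $0<t\le1$, there is a largest $\rho=\rho(s,t)\in(0,\pi)$ with $\tau(s,\rho)=t$, and $\tau(s,R)\ge t$ for $R\ge\rho$.

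To work \textit{in the frame} $(s_0,R)$ is to apply \eqref{scale} with $b=b(s_0,R)$. In the new variables the frame is $(0,R)$, with slope $1$ and time scale $R$. We restrict the new time to $[0,t_1]$, where
\begin{equation}\label{t1}
t_1=\min\{R,\ \bar t\,T(|b|)\}\lesssim\bar t^{\,1/2},
\end{equation}
and use the corresponding $I$, $m$ and $\|\cdot\|_*$. The length $\rho$ attached to a given point of space-time does not depend on the frame.

\begin{lemma}\label{frame}
In every frame,
\begin{equation}\label{rho}
\LL\big(b(s,\rho(s,t)),1\big)+|\log(\rho(s,t)/t)|\lesssim\ep\log m(s,t).
\end{equation}
Moreover, $E=e^{-\nu t\Lambda}(X_0-e^{is})$ satisfies $|E'|\lesssim\ep m^\eta$ and $\osc_IE(t)\lesssim\ep R$.
\end{lemma}
\begin{proof}
For $0<t\le R$ we have $(h+R+|s|)^2/(hR)\le m^2\max\{h/t,t/h\}$. So \eqref{chain} gives
\begin{equation}\label{D0}
\LL(D_{X_0}(s,r),1)\lesssim\ep\big(\log m+|\log(h/t)|\big).
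\end{equation}
Take $r=s+\rho$. Since $\rho/t=T(|b(s,\rho)|)$, we have $|\log(\rho/t)|\lesssim\LL(b(s,\rho),1)$, and the last term can be absorbed. This proves \eqref{rho}.

Let $U_0=X_0-e^{is}$. By \eqref{D0}, $|U_0(r)-U_0(s)|\lesssim\ep h\,m^\eta\max\{h/t,t/h\}^\eta$. Integrating against $P_t'(s-r)$ gives the bound for $E'$. The case $s=0$, $t=R$ gives $|U_0(r)-U_0(0)|\lesssim\ep R(1+|r|/R)^{1+\eta}$. For $s\in I$, the function $P_t(s-r)-P_t(-r)$ has $L^1$ norm at most $2$ and is $O(R^2|r|^{-3})$ for $|r|\ge2R$. The oscillation bound follows.
\end{proof}

Let $V$ be the derivative of the difference of two solutions. We define
\[
n_V(s,t)=\frac1{|b(s,\rho)|}\Big(\frac1{\rho t}\int_{t/2}^t\int_{s-\rho}^{s+\rho}|V|^p\Big)^{1/p},\qquad\rho=\rho(s,t).
\]
This is invariant under \eqref{scale}. In the frame $(s,\rho(s,t))$ it is the $L^p$ average of $V$ over $I\times[R/2,R]$.

\begin{lemma}\label{cover}
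Fix a frame and $t\le t_1$. If $n_V(s,t)\le A\,m(s,t)^\eta$ for all $s$, then
\[
\int_{t/2}^t\int_\T|\omega m^{4\eta}V|^p\lesssim A^p\int_{t/2}^t\int_\T(\omega m^{6\eta})^p .
\]
\end{lemma}
\begin{proof}
Cover $\T$ by finitely many arcs $\{|x-s|<\rho(s,t)\}$, with overlap at most two. By \eqref{rho}, $\rho\le tm^{1/2}\le2^{-1/2}(2R+|s|)$ and $|b(s,\rho)|\le m^\eta$. Thus $\omega$ and $m$ vary by bounded factors on each arc times $[t/2,t]$. Now sum over the arcs.
\end{proof}

\subsection{Analysis of the kernels}
Fix a frame, and set $\mu=m(s,t)+h/t$ and $w=\min\{1,(h/t)^\alpha\}$. A solution is \textit{$\delta$-tame} in this frame if, for $0<t\le t_1$ and all $s,r$,
\begin{equation}\label{tame}
\LL(D_X(s,r,t),1)\le\delta\log\mu,\qquad |d_X(r,t)-d_X(s,t)|\le\delta\mu^\eta w .
\end{equation}
The first condition implies $|D_X-1|\lesssim\delta\mu^{\eta/2}$. The small parameter in what follows is
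\[
\kappa=\delta+t_1^\eta .
\]

\begin{lemma}\label{ker}
Let $X,Y$ be $\delta$-tame, $Z=X-Y$, $V=Z'$, and $v=|V(s)|+|V(r)|+|D_Z(s,r)|$. Then
\begin{gather}
h|\partial_rB_X|+h^2|\partial_s\partial_rB_X|+|F_X(r)-F_X(s)|\lesssim\kappa\mu^{2\eta}w,\qquad |F_X(r)-i|\lesssim\kappa\mu^{2\eta},\label{B1}\\
|B_X-B_Y|+h|\partial_r(B_X-B_Y)|+h^2|\partial_s\partial_r(B_X-B_Y)|+\sum_{x=r,s}|F_X(x)-F_Y(x)|\lesssim\mu^\eta v.\label{B2}
\end{gather}
\end{lemma}
\begin{proof}
For both solutions, $D(s,r)$, $d(s)$ and $d(r)$ lie in the annulus $\mu^{-\delta}\le|z|\le\mu^\delta$. Any two of its points are joined inside it by a path of length comparable to their distance. On this annulus the Lipschitz constant of $F$ is $O(\mu^{C\delta})$. So are the derivatives of orders $1,2,3$ of $B$ as a function of $(r+s,D)$. We take $\delta$ so small that $\mu^{C\delta}\le\mu^\eta$ for all the constants $C$ which arise.

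By \eqref{dD}, the quantity $h|\partial_rD|+h|\partial_sD|+h^2|\partial_s\partial_rD|$ is $O(v)$ for $Z$. For $X$ and $Y$ it is both $O(\mu^\delta)$ and $O(\delta\mu^\eta w)$. The latter bound uses \eqref{tame} and $D=(e^{ir}-e^{is})^{-1}\int_s^rd(x)ie^{ix}dx$. The chain rule now gives \eqref{B2}. It also bounds the first expression in \eqref{B1} by $C\mu^\eta(h+\delta\mu^\eta w)$, while $|F_X(r)-i|\lesssim\delta\mu^{2\eta}+|r|$.

Finally, $h$ and $|r|$ are at most $\min\{\pi,\mu t\}\lesssim\kappa\mu^\eta$. If $h\le t$, then also $h\le tw\lesssim\kappa w$. This proves \eqref{B1}.
\end{proof}

\subsection{The difference of two solutions}
\begin{lemma}\label{diff}
Let $X,Y,Z,V$ be as in Lemma~\ref{ker}. Let $\zeta(t)\in[0,1]$ be Lipschitz, let $c(t)$ be bounded and measurable, and set $E=\zeta(0)e^{-\nu t\Lambda}Z(\cdot,0)$. Then
\[
\|\zeta V\|_*+R^{2\alpha-1}\sup_{t\le t_1}\|\zeta Z-E\|_{\dot C^{2\alpha}(I)}\lesssim\|E'\|_*+\|(Z-c)\partial_t\zeta\|_*+\kappa\|m^{4\eta}\zeta V\|_* .
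\]
\end{lemma}
\begin{proof}
Let $\chi=\chi(r-s)$ be a smooth cutoff, equal to $1$ for $h\le R/4$ and to $0$ for $h\ge R/2$, with $|\chi'|\lesssim1/R$. We apply \eqref{dec} to $F_X-i$ and differentiate in $s$. In distributions,
\[
\partial_tX'=-\tfrac14\Lambda F_X+\partial_sg_X+f_X,
\]
where
\begin{align*}
g_X&=\int\chi\,\partial_rB_X\,(F_X(r)-F_X(s))\,dr+\Big(\int\chi\,\partial_rB_X\,dr\Big)(F_X(s)-i),\\
f_X&=\int\partial_s\big[(1-\chi)\partial_rB_X\big](F_X(r)-i)\,dr .
\end{align*}
Let $g=g_X-g_Y$ and $f=f_X-f_Y$. Each of their terms has one factor controlled by \eqref{B1} and one controlled by \eqref{B2}. In $\int\chi\,\partial_r(B_X-B_Y)\,dr$ we first integrate by parts, and use that $1/R\le w/h$ for $h\le R$. We obtain
\[
|g|\lesssim\kappa\int_{h\le R}\mu^{3\eta}v\,\frac wh\,dr,\qquad |f|\lesssim\kappa\int_{h\ge R/4}\mu^{3\eta}v\,\frac{dr}{h^2}.
\]
Write $r=s+y$ with $|y|\le\pi$. Then $v\lesssim|V(s)|+|V(s+y)|+\int_0^1|V(s+\vartheta y)|\,d\vartheta$, and for $0\le\vartheta\le1$,
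\[
\omega(s)\mu^{3\eta}\le(1+|y|/R)^{3/4+3\eta}\,(\omega m^{3\eta})(s+\vartheta y).
\]
We apply Minkowski's inequality at each time. Since $\int_{h\le R}w/h\,dr\lesssim\log(2R/t)\lesssim m^\eta$ and $\frac34+3\eta<1$, this gives
\begin{equation}\label{gf}
\|\zeta g\|_*+R\|\zeta f\|_*\lesssim\kappa\|m^{4\eta}\zeta V\|_* .
\end{equation}

Next let $\Psi=\nu V-\frac14(F_X-F_Y)$. Where $d_X$ and $d_Y$ are both within $\frac12$ of $1$, we use \eqref{ell}. Elsewhere \eqref{tame} forces $\delta\log m\gtrsim1$, so that $|\Psi|\lesssim m^{C\delta}|V|\lesssim\delta m^\eta|V|$. Thus, everywhere,
\begin{equation}\label{psi}
|\Psi|\le k\nu|V|+C\delta m^\eta|V| .
\end{equation}
As $|V|\lesssim\delta m^\eta$, the norms in \eqref{gf} and $\|\Psi\|_*$ are finite by \eqref{mnorm}. The function $W=\zeta V-E'$ tends to $0$ in distributions as $t\to0$, and
\[
\partial_tW+\nu\Lambda W=\Lambda(\zeta\Psi)+\partial_s\big(\zeta g+(Z-c)\partial_t\zeta\big)+\zeta f .
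\]
Insert \eqref{gf} and \eqref{psi} in \eqref{lin1}, and absorb the term $k^{1/2}\nu\|\zeta V\|_*$. This bounds $\|\zeta V\|_*$, and hence $\|\zeta\Psi\|_*$. The H\"older bound then follows from \eqref{lin2}.
\end{proof}

\section{Short-time estimates and uniqueness}\label{short}
\begin{lemma}\label{apriori}
There are $t_*\in(0,1]$ and $\ep_1>0$ with the following property. Let $X$ be a regular solution on $[0,\bar t]$, with $\bar t\le t_*$ and $[X_0]\le\ep\le\ep_1$. Then $X$ is $C\ep$-tame in every frame, $X''\in L^p_{\rm loc}$ for $t>0$, and
\begin{gather}
\LL\big(D_X(s,r,t),\,b(s,\max\{h,\rho(s,t)\})\big)\lesssim\ep,\qquad [X(t)]\lesssim\ep,\label{A1}\\
\|d_X(t)-1\|_{C^{2\alpha}}+\|\partial_tX(t)\|_{L^\infty}\lesssim\ep t^{-1/2}.\label{A2}
\end{gather}
\end{lemma}
\begin{proof}
In each frame write $U=X-e^{is}$, and define
\[
\Theta(\bar t)=\sup_{\rm frames}\ \sup_{t\le t_1}\Big\{\frac{\osc_IU(t)}R+\Big(\frac{2t}R-1\Big)_+\Big(\|U'(t)\|_{L^\infty(I)}+R^\alpha\|U'(t)\|_{\dot C^\alpha(I)}\Big)\Big\}.
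\]
Since $X$ is regular, $\tau/R$ is bounded above and below, by constants depending on $X_0$. For $\bar t\ge t'>0$, the frames with $\tau\le t'$ contribute a constant to $\Theta$, and the others contribute an equicontinuous family. So $\Theta$ is continuous.

As $\bar t\to0$, the first term is at most $C\ep+o(1)$, by \eqref{dist} and continuity in $C^1$. The second is nonzero only if $\tau\le2\bar t$, and tends to $0$ uniformly. It therefore suffices to show that $\Theta(\bar t)\lesssim\ep$ whenever $\delta=\Theta(\bar t)+\ep$ and $\bar t$ are below fixed thresholds. By \eqref{t1}, $\kappa$ is then uniformly small.

\textit{Step 1: tameness.} We claim the first bound in \eqref{A1}, with $\delta$ in place of $\ep$. For $h\le\rho=\rho(s,t)$, use the second term of $\Theta$ at the final time of the frame $(s,\rho)$. For $h\ge\rho$, use the first term in the frame $(s,h)$, which is allowed because $\tau(s,h)\ge t$.

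Now work in an arbitrary frame. The claim, \eqref{chain} and \eqref{rho} give $\LL(D_X,1)\lesssim\delta\log\mu$. If $h\le\rho$, the frame $(s,\rho)$ and \eqref{rho} give
\[
|d_X(r)-d_X(s)|\lesssim\delta|b(s,\rho)|(h/\rho)^\alpha\lesssim\delta m^\eta w .
\]
If $h>\rho$, then $w\ge m^{-\eta/2}$, while $|d_X(r)-d_X(s)|\lesssim\delta\mu^{\eta/2}$. So $X$ is $C\delta$-tame.

\textit{Step 2: comparison with the circle.} Apply Lemma~\ref{diff} with $Y=e^{is}$ and $\zeta=1$. We have $|U'|\lesssim\delta m^\eta$, so Lemma~\ref{frame} and \eqref{mnorm} give, in every frame,
\begin{equation}\label{osc}
\osc_IU(t)\lesssim(\ep+\kappa\delta)R,\qquad t\le t_1 .
\end{equation}

\textit{Step 3: comparison with a translate.} Fix $y\in(0,\pi]$ and let $Y(s,t)=e^{-iy}X(s+y,t)$. This is a solution, with $D_Y(s,r)=D_X(s+y,r+y)$. In every frame, $Z=X-Y=U(s)-e^{-iy}U(s+y)$. With $V=Z'$, set
\[
N_y=\sup_{s\in\T,\ 0<t\le\bar t}\frac{\rho(s,t)}y\,n_V(s,t).
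\]
Tameness in the frame $(s,\rho)$ gives $n_V(s,t)\lesssim\delta(1+y/\rho)^\eta$. Hence $N_y<\infty$, and the points with $\rho<y$ contribute $O(\delta)$.

Consider a frame with $R\ge y$ and $t_1\ge R/2$. In it $Y$ is $C\delta$-tame. Let $\zeta$ increase linearly from $0$ at $R/8$ to $1$ at $R/4$, and be constant otherwise. With $c=(1-e^{-iy})U(0,t)$,
\[
|Z-c|\le|U(s)-U(s+y)|+y|U(s+y)-U(0)|\lesssim\delta y\,m^\eta .
\]
For $t\ge R/8$, \eqref{rho} gives $n_V(s,t)\lesssim N_y(y/R)m^\eta$. We sum Lemma~\ref{cover} over the times $2^{-j}t_1\ge R/8$ and find $\|m^{4\eta}\zeta V\|_*\lesssim N_yy/R$. By Lemma~\ref{diff},
\begin{equation}\label{trans}
\|\zeta V\|_*+R^{2\alpha-1}\sup_{t\le t_1}\|\zeta Z\|_{\dot C^{2\alpha}(I)}\lesssim(\delta+\kappa N_y)\,y/R .
\end{equation}
In the frame $(s,\rho(s,t))$ we have $t_1=R$ and $n_V(s,t)\lesssim\|\zeta V\|_*$. Taking the supremum gives $N_y\le C\delta+\frac12N_y$, so $N_y\lesssim\delta$ uniformly in $y$.

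With Lemma~\ref{cover}, this bound on difference quotients shows that $X''\in L^p_{\rm loc}$. Next divide \eqref{trans} by $y$ and let $y\to0$. We have $Z/y\to iU-U'$, and $|U'|\lesssim\delta$ on $I\times[R/2,t_1]$. Therefore
\begin{equation}\label{hol}
R^{2\alpha}\|U'(t)\|_{\dot C^{2\alpha}(I)}\lesssim\delta,\qquad R/2\le t\le t_1 .
\end{equation}

\textit{Step 4: conclusion.} For any $\vartheta>0$, interpolation on $I$ gives
\[
\|U'\|_{L^\infty(I)}+R^\alpha\|U'\|_{\dot C^\alpha(I)}\le\vartheta R^{2\alpha}\|U'\|_{\dot C^{2\alpha}(I)}+C_\vartheta R^{-1}\osc_IU .
\]
We choose $\vartheta$ small, and then the thresholds for $\delta$ and $\bar t$. By \eqref{osc} and \eqref{hol}, $\Theta\le\frac12\delta+C\ep$, so $\delta\lesssim\ep$. Step 1 and Lemma~\ref{chord}(c) now give tameness and \eqref{A1}.

The original variables are those of the frame $(0,\pi)$, in which $m\approx\mu\approx1/t$. Here $|d_X-1|\lesssim\ep t^{-\eta}$, $\rho\gtrsim t^{1+\eta}$ and $|b(s,\rho)|\lesssim t^{-\eta}$. For $h\le\rho$ we use \eqref{hol} in the frame $(s,\rho)$, and for $h>\rho$ the uniform bound. As $2\alpha\le\frac13$, this gives the first part of \eqref{A2}. Finally, since $\cN(e^{is})=0$,
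\[
\partial_tX=-\frac14H(F_X-F_\circ)+\int\partial_rB_X(F_X-F_\circ)(r)\,dr+\int\partial_r(B_X-B_\circ)(F_\circ(r)-F_\circ(s))\,dr .
\]
By \eqref{tame}, $F_X-F_\circ=ie^{is}(F(d_X)-1)$ is $O(\ep t^{-\alpha-2\eta})$ in $C^\alpha$. By Lemma~\ref{ker}, the integrals are $O(\ep t^{-5\eta})$. This completes \eqref{A2}.
\end{proof}

\begin{lemma}\label{uniq}
If $\ep$, $\delta$ and $\bar t$ are small enough, then two solutions with datum $X_0$ which are $\delta$-tame in every frame coincide on $[0,\bar t]$.
\end{lemma}
\begin{proof}
Let $V$ be the derivative of their difference. By tameness, $N=\sup n_V$ is finite. Summing Lemma~\ref{cover} over the times $2^{-j}t_1$ gives $\|m^{4\eta}V\|_*\lesssim N$ in every frame. Lemma~\ref{diff}, with $\zeta=1$ and $E=0$, gives $\|V\|_*\lesssim\kappa N$. Using the frames $(s,\rho(s,t))$, we conclude that $N\le\frac12N$.
\end{proof}

\section{Global well-posedness and convergence}\label{global}
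\subsection{The dissipative modes}
As in \cite{GJH}, we write
\[
X=a_0(t)+a_1(t)e^{is}+\cY,\qquad \cY=\sum_{n\ne0,1}y_ne^{ins}.
\]
Set $\ee(t)=\|\cY(t)\|_{C^{1,\alpha}}$, $\|\cY\|^2_{\dot H^{1/2}}=\int\cY\cdot\Lambda\cY$ and $\gamma_*=\min\{\gamma_0,2\}$. Since $F$ need not be differentiable, we use its monotonicity in place of a linearization.

\begin{lemma}\label{energy}
There is $\ee_0>0$ such that, at any positive time when $|a_1-1|\le\frac14$ and $\ee\le\ee_0$,
\[
|\dot a_0|+|\dot a_1|\lesssim\ee,\qquad \frac d{dt}\|\cY\|_{\dot H^{1/2}}^2\le-\frac{\gamma_*}2T(|a_1|)(1-C\ee)\|\cY\|_{\dot H^{1/2}}^2 .
\]
\end{lemma}
\begin{proof}
By \eqref{scale} we may assume that $a_1=1$ at the given time. Since $\mathcal K_X$ annihilates $i(X-a_0)$, we have $\partial_tX=\mathcal K_X\Phi$, where
\[
\Phi=F_X-ie^{is}-i\cY,\qquad \|\Phi\|_{L^2}\lesssim\|\cY'\|_{L^2}.
\]
The function $\int\partial_rB_\circ\Phi\,dr$ is a multiple of $e^{is}$, and $|\partial_r(B_X-B_\circ)|\lesssim\ee h^{\alpha-1}$ by \eqref{dD}. So \eqref{dec} gives $\|\partial_tX\|_{L^2}\lesssim\ee$, which proves the first claim. Pairing with $\Lambda\cY=H\cY'$ gives
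\[
\frac d{dt}\|\cY\|_{\dot H^{1/2}}^2\le-\frac12\int\Phi\cdot\cY'+C\ee\|\cY'\|_{L^2}^2 .
\]

Write $\cY'=ie^{is}u$. As $\cT$ is Lipschitz near $1$, $F(1+u)=\cT(1+\re u)+i\im u+O(|u|^2)$. By \eqref{law}, $(\cT(1+x)-1)x\ge\gamma_0x^2-C|x|^3$ for small $x$. Hence
\[
\int\Phi\cdot\cY'\ge\mathcal Q-C\ee\|\cY'\|_{L^2}^2,\qquad \mathcal Q=\int\gamma_0(\re u)^2+(\im u)^2-i\cY\cdot\cY' .
\]
By Parseval's identity, $\mathcal Q=2\pi\sum_{j\ge1}(\gamma_0A_j+A_j')$, where, with $y_0=0$,
\[
A_j=\tfrac12\big|(j+1)y_{1+j}-(j-1)\overline{y_{1-j}}\big|^2,\qquad A_j'=\tfrac12(j^2-1)\big|y_{1+j}+\overline{y_{1-j}}\big|^2 .
\]
We have $A_1'=0$ and $A_j+A_j'=j\big((j+1)|y_{1+j}|^2+(j-1)|y_{1-j}|^2\big)$. Therefore $\mathcal Q\gtrsim\|\cY'\|_{L^2}^2$ and $\mathcal Q\ge\gamma_*\|\cY\|^2_{\dot H^{1/2}}$. The second claim follows.
\end{proof}

\subsection{Proof of the main theorem}
We use the following local result of Rodenberg \cite{Rod}. Let $\cT$ be smooth with $\cT,\cT'>0$, and let $h^{1,\alpha}$ be the closure of the smooth functions in $C^{1,\alpha}$, $0<\alpha<1$. Every well-stretched $X_0\in h^{1,\alpha}$ has, for some $\bar t>0$, a unique solution in $C([0,\bar t];h^{1,\alpha})\cap C^1([0,\bar t];h^{0,\alpha})$.

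\begin{proof}[Proof of Theorem~\ref{main}]
By \eqref{scale} we may assume that the problem is normalized.

\textit{Step 1: smooth laws and smooth well-stretched data.} Let $X$ be the maximal solution given by \cite{Rod}. Fix a constant $\ell>0$ with $2\ell\,T(r)\le t_*$ for $r\in[\frac12,2]$. Lemma~\ref{apriori} controls $X$ up to time $2\ell$. It gives $\|\cY\|_{C^{1,2\alpha}}+|a_1-1|\lesssim\ep$ on $[\ell,2\ell]$.

Suppose that $\ee\le\ee_0$ and $|a_1-1|\le\frac14$ on $[\ell,t']$. There $[X]\lesssim\ee$, so after decreasing $\ee_0$ we may renormalize at time $t-\ell$ and apply \eqref{A2}. For $2\ell\le t\le t'$, this and interpolation give
\begin{equation}\label{iter}
\|\cY(t)\|_{C^{1,2\alpha}}+\|\partial_tX(t)\|_{L^\infty}\lesssim\ee(t-\ell),\qquad \ee(t)\le\vartheta\,\ee(t-\ell)+C_\vartheta\|\cY(t)\|_{\dot H^{1/2}}
\end{equation}
for any $\vartheta>0$. Lemma~\ref{energy} gives $\|\cY\|_{\dot H^{1/2}}\lesssim\ep e^{-ct}$ for some $c>0$. Choosing $\vartheta=\frac12e^{-c\ell}$, we get $\ee\lesssim\ep e^{-ct}$ by induction. Then $|\dot a_0|+|\dot a_1|\lesssim\ep e^{-ct}$. For small $\ep$, a continuity argument shows that these bounds hold as long as $X$ exists.

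If the maximal time were finite, $X(t)$ would converge in $C^{1,\alpha}$ to a well-stretched element of $C^{1,2\alpha}\subset h^{1,\alpha}$, and could be continued. So $X$ is global, and $a_j=\widetilde a_j+O(\ep e^{-ct})$.

Now $\ee$ and $|T(|a_1|)-T(|\widetilde a_1|)|$ have integrals $O(\ep)$ over $[\ell,\infty)$. Lemma~\ref{energy} therefore improves the decay to $\|\cY\|_{\dot H^{1/2}}\lesssim\ep e^{-\lambda t}$. Repeating the induction with $\lambda$ in place of $c$ gives (iii). The estimates in (i) and (ii) follow from Lemma~\ref{apriori} for $t\le2\ell$, with $r=s+\rho(s,t)$. For later times they follow from the bounds just proved, with $r=s+\pi$.

\textit{Step 2: approximation.} Mollifying $x\mapsto\log\cT(e^x)$ gives smooth laws $\cT_n\to\cT$ which satisfy \eqref{law}. Let $\varphi_n\ge0$ be a standard mollifier supported in $|y|\le1/n$, and set
\[
X_0^n(s)=\int\varphi_n(y)e^{-iy}X_0(s+y)\,dy .
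\]
Then $X_0^n\to X_0$ uniformly. If $h\ge1/n$, then $D_{X_0^n}(s,r)$ is an average of $D_{X_0}(s+y,r+y)$, so it equals $b(s,h)(1+O(\ep))$ by \eqref{chain}. For $|x-s|\le2/n$, \eqref{dist} gives $X_0(x)=a+be^{ix}+O(\ep|b|/n)$, with $b=b(s,2/n)$. Differentiating the mollifier, we get $D_{X_0^n}(s,r)=b(1+O(\ep))$ for $h\le1/n$. Thus $X_0^n$ is well stretched, and $[X_0^n]\lesssim\ep$ by Lemma~\ref{chord}(c).

Let $X^n$ be the solutions from Step 1. Their data converge uniformly and $|\partial_tX^n|\lesssim1+t^{-1/2}$. For $t\ge t'>0$ they are bounded in $C^{1,2\alpha}$ and uniformly well stretched. A subsequence therefore converges uniformly on bounded time intervals, and in $C^{1,\alpha}$ locally in $t>0$. We can pass to the limit in \eqref{dec}, so the limit $X$ is a solution. It inherits the estimates; for the last claim of (ii), note that $\rho(s,t)\gtrsim t^{1+\eta}$ uniformly in $n$. Lemma~\ref{apriori}, started at positive times, gives $X''\in L^p_{\rm loc}$.

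\textit{Step 3: uniqueness and continuity.} Let $Y$ be a solution with datum $X_0$ and $[Y(t_n)]\le\ep_1$ for some $t_n\to0^+$. Then $Y(t_n+\cdot)$ is regular, so Lemma~\ref{apriori} applies to it. For each fixed frame, the slope and time scale of $Y(t_n)$ converge to those of $X_0$. Passing to the limit in \eqref{tame}, we see that $Y$ is $C\ep_1$-tame in every frame of $X_0$, for small $\bar t$. The same is true of $X$.

After decreasing $\ep_1$ and then $\ep_0$, Lemma~\ref{uniq} gives $X=Y$ for a short time. At any positive time when they agree, both are regular and have distortion at most $\ep_1$. So the argument can be restarted, and $X=Y$ throughout. Finally, (iv) follows from uniqueness and the compactness argument of Step 2.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Extend $\cT|_J$ by power laws, so that \eqref{law} holds. By Remark~\ref{examples}(c), Theorem~\ref{main} applies to the extended law. By (ii), $|X'|\in J$, so $X$ solves the original problem. The last claim also follows from (ii), since then $|D_{X_0}-1|\le\frac\pi2\ep$.
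\end{proof}

\section{Failure of desingularization for degenerate laws}\label{counter}
\subsection{Circular strings}
We first extend the reduction of \cite{TW} to general laws. Let $X$ be a regular solution with $|X_0|\equiv1$, oriented counterclockwise. Define $c(t)$ by
\[
\dot c=\frac1{8\pi}\int T(|X'|)\frac{X'^2}{X-c}\,dr,\qquad c(0)=0,
\]
and put $z=X-c$ and $q=|z|^2-1$. Let $\Delta$ denote the increment from $s$ to $r$. The identities $2z(s)\cdot\Delta z=\Delta q-|\Delta z|^2$ and $\Delta q=z(r)\overline{\Delta z}+\overline{z(s)}\Delta z$ turn \eqref{eq} into
\[
\partial_tq(s)=\frac1{4\pi}\pv\int T(|z'(r)|)\re\Big[\frac{z'(r)^2z(s)}{(\Delta z)^2z(r)}\Big]\Delta q\,dr .
\]
The kernel is positive near the diagonal and bounded elsewhere. Evaluating at the extrema of $q$ gives $\frac d{dt}\|q\|_{L^\infty}\le C_X\|q\|_{L^\infty}$. So $q\equiv0$, and $c$ exists as long as $X$ does.

Thus $X=c+e^{ix(s,t)}$. We take $x$ as the space variable, and let $f=\partial s/\partial x$ and $\sigma=\cT(1/f)$. Then
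\[
\cN=\frac{e^{ix}}{8\pi}\pv\int\sigma(x+\varphi)\cos\varphi\,\Big(i\cot\frac\varphi2-1\Big)d\varphi,\qquad \dot c=-\frac{e^{ix}}{8\pi}\int\sigma(x+\varphi)e^{i\varphi}d\varphi .
\]
Subtracting, we find $\partial_tx=-\frac14H\sigma$. Hence
\begin{equation}\label{tang}
f_t+(fv)_x=0,\qquad v=-\tfrac14H\sigma .
\end{equation}

\subsection{A barrier}
\begin{proof}[Proof of Theorem~\ref{neg}]
It suffices to find data with $[X_0^n]\lesssim\ep$ for small $\ep$. Let $\varsigma=-1$ for the first law and $\varsigma=1$ for the second. Set
\[
\varpi=\tfrac1n+1-\cos x,\qquad \bar f=A_n\big(e^{\Gamma t}\varpi^{\ep/2}\big)^\varsigma,\qquad 0\le t\le t_0=1/\Gamma .
\]
Here $A_n=1+O(\ep)$ makes the mean of $\bar f(\cdot,0)$ equal to one, and $\Gamma$ is chosen below. Let $s_n(x)=\int_0^x\bar f(\cdot,0)$, and define $X_0^n(s_n(x))=e^{ix}$. These data are smooth and converge uniformly to an embedding.

The functions $\log\varpi$ are bounded in $BMO$, and $s_n(x)-x=O(\ep)$. By Remark~\ref{examples}(b), the map $x\mapsto e^{is_n(x)}$ has distortion $O(\ep)$. The same then holds for its inverse. Indeed, let $\xi$ and $\xi'$ be the ratios in \eqref{dist} for a triple and for its image, with $|\xi'|\le1$. If $|\xi|\le1$, then $|\xi-\xi'|\lesssim\ep$. If $|\xi|>1$, then $|1/\xi-1/\xi'|\lesssim\ep$, which gives the same bound. So $[X_0^n]\lesssim\ep$.

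By the uniqueness in \cite{Rod}, applied with an exponent below $\alpha$, the solution $X^n$ keeps the symmetry $X(-s)=\overline{X(s)}$. Hence $f$ is even and $x(0,t)=0$. We claim that $j=\varsigma(f-\bar f)\le0$ on $[0,t_0]$.

For both laws, $\bar\sigma=\cT(1/\bar f)$ is a smooth function of $\varpi$ up to $\varpi=0$. It is therefore bounded in $C^2$, uniformly in $n$, $\Gamma$ and $t\le t_0$. So the odd function $\bar v=-\frac14H\bar\sigma$ satisfies $|\bar v_x|\le C_\ep$ and $|\bar v|\le C_\ep|\sin x|$. Since $|\bar f_x\sin x|\le\bar f$, we can fix $\Gamma$, independent of $n$, with $|(\bar f\bar v)_x|\le\Gamma\bar f$. Then \eqref{tang} gives
\begin{equation}\label{jineq}
j_t+(jv)_x\le\tfrac14\mathcal A\phi,\qquad \mathcal A\phi=-(\bar fH\phi)_x,\qquad\phi=\varsigma(\bar\sigma-\sigma).
\end{equation}
The function $\phi$ has the same sign as $j$. All terms are in $L^2_{\rm loc}$, because $(X^n)''$ is.

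If $\psi\in H^1(\T)$ is even and nonnegative, then at almost every $x$ with $\psi(x)=0$,
\[
\mathcal A\psi(x)=\frac1\pi\int_0^\pi\frac{\bar f(x)(1-\cos x\cos y)-\bar f_x(x)\sin x\,(\cos y-\cos x)}{(\cos y-\cos x)^2}\,\psi(y)\,dy\ge0 ,
\]
since $1-\cos x\cos y\ge|\cos y-\cos x|$. Applying this to $\phi_-$ and to $\phi_+$ gives
\[
\int_{\{\phi>0\}}\mathcal A\phi\le\int_{\{\phi>0\}}\mathcal A\phi_+\le\int_\T\mathcal A\phi_+=0 .
\]
Integrating \eqref{jineq} over $\{j>0\}$, we obtain $\frac d{dt}\int j_+\le0$. As $j=0$ at $t=0$, the claim follows.

Now integrate the inequality $j\le0$ from $0$ to $x(s,t)$, and let $n\to\infty$. For $t\le t_0$ we get
\[
|X(s,t)-X(0,t)|\lesssim|s|^{1/(1-\ep)}\quad\text{if }\varsigma=-1,\qquad |X(s,t)-X(0,t)|\gtrsim|s|^{1/(1+\ep)}\quad\text{if }\varsigma=1 .
\]
These are the stated limits.

Finally, suppose that the conclusion of Theorem~\ref{main} held for one of these laws. By (i), the solutions with data $X_0^n$ would agree initially with those of \cite{Rod}, and so be regular. By (ii) and (iv), they would satisfy our assumptions and converge to a solution. That solution would be $C^1$ and well stretched for $t>0$, contradicting the bounds above.
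\end{proof}

\begin{remark}
For $\cT(r)=r^\gamma$ with large $\gamma$, the same proof works with $\varsigma=-1$ and $\ep=2/\gamma$, since $\bar\sigma$ is then a multiple of $\varpi$. Thus, even for power laws, the smallness assumption in Theorem~\ref{main} cannot be removed, and the threshold is $O(1/\gamma)$.
\end{remark}

\end{document}
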